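\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
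\newcommand{\lp}{\lessapprox}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}
\renewcommand{\pmod}[1]{\ (\textnormal{mod } #1)}

\title{On the exponent of distribution of Dirichlet convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Dirichlet convolutions $\alpha*\beta$ of length $x$ are equidistributed in a fixed residue class to moduli up to $x^{5/8-o(1)}$, with triply-well-factorable weights. The factors may have any lengths between $x^\eps$ and $x^{1-\eps}$, which is the whole range of the generalized Elliott--Halberstam conjecture; at this level, Pascadi required one factor to be shorter than $x^{3/8}$. For factors of equal length, where Zhang's method gives the exponent $13/24$, well-factorable weights suffice. One may also keep absolute values over a smooth part of the modulus of size $x^{1/2-o(1)}$. The proof uses a large sieve inequality for exceptional Maass forms which strengthens Pascadi's on average over the level. We give applications to primes and to Hecke eigenvalues at primes.
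\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a finitely supported sequence $g$ and coprime integers $a$ and $q\ge1$, write
\[
 \Delta(g;q,a):=\sum_{n\equiv a\pmod q}g(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}g(n).
\]
The Bombieri--Vinogradov theorem is a consequence of a statement in which primes play no role. Suppose that
\begin{equation}\label{eq:hyp}
\begin{gathered}
 (\alpha_m)_{m\sim M}\text{ and }(\beta_n)_{n\sim N}\text{ are divisor-bounded},\qquad MN\asymp x,\qquad x^\eps\le N\le M,\\
 \text{and at least one of the two sequences satisfies the Siegel--Walfisz condition}
\end{gathered}
\end{equation}
(see Definition~\ref{def:sw}). Then by work of Motohashi \cite{Mo}, for any $A>0$ and $\vartheta<\frac12$ one has
\begin{equation}\label{eq:geh}
 \sum_{q\le x^\vartheta}\max_{(a,q)=1}|\Delta(\alpha*\beta;q,a)|\ll\frac{x}{(\log x)^A}.
\end{equation}
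The generalized Elliott--Halberstam conjecture, which goes back to Bombieri--Friedlander--Iwaniec \cite{BFI}, asks for the same bound for every $\vartheta<1$. It would imply that there are infinitely many gaps between primes of size at most $6$ \cite{Po2}.

Starting with Fouvry--Iwaniec \cite{FI} and Fouvry \cite{Fo}, exponents well above $\frac12$ have been reached by fixing $a$ and replacing the absolute values with factorable weights.

\begin{definition}[Factorable weights \cite{BFI,M2}]
A sequence $(\lambda_q)$ is \emph{well-factorable} of level $Q$ if, whenever $Q=Q_1Q_2$ with $Q_i\ge1$, it is the Dirichlet convolution of two $1$-bounded sequences supported in $[1,Q_1]$ and $[1,Q_2]$. It is \emph{triply-well-factorable} of level $Q$ if the analogous property holds for all factorizations $Q=Q_1Q_2Q_3$.
\end{definition}

Bombieri--Friedlander--Iwaniec \cite{BFI} obtained the level $Q=x^{4/7-\eps}$ for the primes with well-factorable weights. With triply-well-factorable weights, the exponent was raised to $\frac35$ by Maynard \cite{M2}, to $\frac{66}{107}$ by Lichtman \cite{Li}, and to $\frac58$ by Pascadi \cite{P2}. At these levels, the underlying convolution estimates cover only $N\le x/Q$, so that the admissible range shrinks as the level grows; in \cite{P2} it is $N\le x^{3/8}$. This is enough for the primes, because the long variables in Heath-Brown's identity carry no coefficients. Yang \cite{Ya} has recently treated further convolutions having a long variable of this kind. For two arbitrary sequences of equal length much less is known. Zhang's method \cite{Zh,Po1}, in the form given by Maynard \cite{M1}, reaches the exponent $\frac{13}{24}\approx0.542$ (with absolute values, for moduli having a factor just below $x^{1/2}$). We are not aware of a larger exponent for factorable weights.

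In this paper we remove the restriction on $N$ altogether, with no loss in the exponent.

\begin{theorem}[Convolutions in APs to large moduli]\label{thm:main}
Let $a\in\Z\setminus\{0\}$, $A,\eps>0$ and $x\ge2$, and let $\alpha,\beta$ satisfy \eqref{eq:hyp}. Suppose that either
\begin{itemize}
\item[$(i)$.] $(\lambda_q)$ is triply-well-factorable of level $Q\le x^{5/8-\eps}$, or
\item[$(ii)$.] $(\lambda_q)$ is well-factorable of level $Q\le x^{1/4-\eps}N^{3/4}$.
\end{itemize}
Then
\[
 \sum_{\substack{q\le Q\\(q,a)=1}}\lambda_q\,\Delta(\alpha*\beta;q,a)\ll_{\eps,A,a}\frac{x}{(\log x)^A}.
\]
\end{theorem}

Here and below, implied constants may also depend on those in \eqref{eq:hyp}. The exponent in $(ii)$ increases from $\frac47$ at $N=x^{3/7}$, where the range of \cite{BFI} ends, to $\frac58$ at $N=x^{1/2}$.

The proof needs the weights to factor at only one place. When the modulus itself has enough divisors, the weights can therefore be arbitrary on four fifths of it, on the logarithmic scale. Let $P^+(q)$ be the largest prime factor of $q$.

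\begin{theorem}[Absolute values up to $x^{1/2}$]\label{thm:abs}
Let $a,A,\eps,x,\alpha,\beta$ be as in Theorem~\ref{thm:main}, and let $(\gamma_d)$ be any $1$-bounded sequence. Then
\[
 \sum_{\substack{q\le x^{1/2-\eps},\ (q,a)=1\\P^+(q)\le x^{\eps/2}}}\Bigg|\sum_{\substack{d\le x^{1/8-\eps}\\(d,a)=1}}\gamma_d\,\Delta(\alpha*\beta;dq,a)\Bigg|\ll_{\eps,A,a}\frac{x}{(\log x)^A}.
\]
\end{theorem}

Both theorems are special cases of Proposition~\ref{prop:conv}. Through Vaughan's identity they apply to the primes.

\begin{corollary}[Primes]\label{cor:primes}
Let $a\in\Z\setminus\{0\}$, $A,\eps>0$, $x\ge2$ and $1\le D\le x^{1/3-\eps}$, and let $(\lambda_q)$ be triply-well-factorable of level $Q\le x^{5/8-\eps}/D$. Then
\[
 \sum_{\substack{d\le D\\(d,a)=1}}\Bigg|\sum_{\substack{q\le Q\\(q,a)=1}}\lambda_q\left(\psi(x;dq,a)-\frac{x}{\varphi(dq)}\right)\Bigg|\ll_{\eps,A,a}\frac{x}{(\log x)^A}.
\]
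Moreover, Theorem~\ref{thm:abs} holds with $\psi(x;dq,a)-x/\varphi(dq)$ in place of $\Delta(\alpha*\beta;dq,a)$.
\end{corollary}

The case $D=1$ is Pascadi's theorem. Since no range of $N$ is missing, we can also treat sequences on the primes for which little Type I information is available.

\begin{corollary}[Hecke eigenvalues at primes]\label{cor:hecke}
Let $F$ be a holomorphic Hecke cusp form of level $1$, with normalized eigenvalues $a_F(n)$. Let $a\in\Z\setminus\{0\}$, $A,\eps>0$ and $x\ge2$, and let $(\lambda_q)$ be triply-well-factorable of level $Q\le x^{5/8-\eps}$. Then
\[
 \sum_{\substack{q\le Q\\(q,a)=1}}\lambda_q\sum_{\substack{p\le x\\p\equiv a\pmod q}}a_F(p)\log p\ll_{F,\eps,A,a}\frac{x}{(\log x)^A}.
\]
\end{corollary}

Our spectral input is Proposition~\ref{prop:ls}, a large sieve inequality for exceptional Maass forms and for the sequences
\[
 a_n=\#\{h,h'\sim H:\ h\ell'-h'\ell=n\},\qquad \ell,\ell'\sim L,\qquad H\le L,
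\]
at level $\ell\ell'$. For such sequences, Pascadi \cite{P1} enlarged the admissible exceptional weight by a factor $H^2/L$. On average over $\ell,\ell'$ we enlarge it by $H^2$. Unlike \cite{P2}, we then need neither Watt's large sieve inequality nor the Kim--Sarnak bound.

\begin{remark}
We have not been able to improve the exponent $\frac58$ itself. At that point the regular spectrum becomes as large as the main term, so Selberg's eigenvalue conjecture would not help our argument. Nor do we prove \eqref{eq:geh} for any $\vartheta>\frac12$, since our residue is fixed and some factorization of the weights is needed.
\end{remark}

\section{Overview}

This section is informal. We take $a=1$, and we suppress smooth weights and factors $x^{o(1)}$.

\subsection{Reduction to sums of Kloosterman fractions}
Let $Q=Q_1Q_2Q_3$, and consider
\[
 \sum_{q_1\sim Q_1}\sum_{q_3\sim Q_3}\Big|\sum_{q_2\sim Q_2}\gamma_{q_2}\Delta(\alpha*\beta;q_1q_2q_3,1)\Big|.
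\]
Suppose first that $Q_1\approx N$. As usual in Linnik's dispersion method, we apply Cauchy--Schwarz in $q_1$ and $m$, and then Poisson summation in $m$. Writing $b=n'q_3$ and $c=nq_3'$, we are left to save a factor $H\approx Q^2/x$ in
\begin{equation}\label{eq:sketch}
 \sum_{b,c\sim NQ_3}\omega_{b,c}\sum_{q_2,q_2'\sim Q_2}\gamma_{q_2}\bar{\gamma_{q_2'}}\sum_{h\sim H}e\left(h\frac{\bar{bq_2}}{cq_2'}\right).
\end{equation}
In \cite{M2,P2} the variable $q_2'$ is merged with $c$ before Cauchy--Schwarz is applied in $b,c$. The diagonal then requires $Q_2\ge H$, and since $NQ_2\le Q$, this forces $N\le x/Q$. We keep both $q_2$ and $q_2'$ inside the square, as in the Type II estimates of \cite{Zh,Po1}, but we use the spectral theory in place of Weil's bound. The diagonal now requires only $Q_2^2\ge H$, which allows $N\le x^{1/2}$. The level of the resulting Kloosterman sums is $H^2$ in both arrangements, which is why the exponent is unchanged.

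\subsection{Short progressions and the exceptional spectrum}
Two obstacles remain. When $N\approx x^{1/2}$, the diagonal is exactly as large as the bound we have to beat. Also, factorability gives only $Q_1\le N$, so the complementary divisor $(n'-n)/q_1$ can be large. In \cite{P2} this divisor is moved to the other argument of the Kloosterman sum, by a positivity argument which uses that the whole modulus lies outside the square.

We deal with both obstacles by first cutting the range of $n$ into progressions with slightly more than $Q_1$ terms. This is van der Corput's device, and is close in spirit to the de-amplification in \cite{M3}. The complementary divisor becomes $x^{o(1)}$. In addition, if $Q_3=1$ then $\omega_{b,c}$ is supported near $b=c$, which gives the missing saving on the diagonal.

The price is that we lose the average over the complementary divisor. The regular spectrum can just afford this. To control the exceptional spectrum we prove Proposition~\ref{prop:ls}. As in \cite{P1}, it reduces to counting modular inverses in the Fourier support of $(a_n)$. We do this count on average over the level with the divisor bound, in the spirit of Grimmelt--Merikoski \cite{GM}.

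\subsection{Structure of paper}
Section~\ref{sec:prelim} collects known results and proves the large sieve inequality. Section~\ref{sec:conv} proves Theorems~\ref{thm:main} and~\ref{thm:abs}, and Section~\ref{sec:primes} deduces the corollaries.

\section{Preliminaries and the exceptional spectrum}\label{sec:prelim}

\subsection{Analytic and combinatorial notation}
We write $n\sim N$ for $N<n\le2N$, $e(y):=e^{2\pi iy}$, $\|y\|$ for the distance from $y$ to $\Z$, and $\mL:=\log x$. A bar over an integer denotes a modular inverse, and $S(m,n;c)$ is the Kloosterman sum. A sequence is \emph{divisor-bounded} if it is $\ll\tau(n)^{O(1)}$. We always assume that $x$ is large, and we call a quantity \emph{negligible} if it is $O_C(x^{-C})$ for every $C$.

Throughout, $\eta>0$ is a small constant, and
\[
 P:=x^\eta,\qquad E:=P^5.
\]
The notation $U\lp V$ means that $U\ll P^CV$ with an \emph{absolute} constant $C$; the implied constant may depend on $\eta$ and on the other fixed parameters. Thus $\tau(n)\lp1$ for $n\le x^{O(1)}$.

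We fix three smooth functions with values in $[0,1]$:
\begin{itemize}
\item $\psi_0$ is supported in $[\frac12,3]$ and equals $1$ on $[1,2]$, and we put $I_0:=\int\psi_0$;
\item $\Phi$ is supported in $\frac14<|y|<1$, and $\sum_{i\in\Z}\Phi(y/2^i)=1$ for $y\ne0$;
\item $w$ is supported in $(1,2)$, and $\sum_{i\in\Z}w(y/2^{i/2})=1$ for $y>0$.
\end{itemize}

\begin{definition}[Siegel--Walfisz condition]\label{def:sw}
A sequence $(\beta_n)_{n\sim N}$ satisfies this condition if, for every $A>0$,
\[
 \Delta\big(\beta\cdot\one_{(\cdot,d)=1};q,b\big)\ll_A\tau(d)^{O(1)}N(\log N)^{-A}
\]
uniformly in $d,q\ge1$ and $b$ coprime to $q$.
\end{definition}

\begin{lemma}[Moduli below the square root]\label{lem:bv}
Under \eqref{eq:hyp}, the bound \eqref{eq:geh} holds for every $\vartheta<\frac12$, even with an additional weight $\tau(q)^{O(1)}$.
\end{lemma}

\begin{proof}
See \cite[Theorem 0]{BFI} or \cite[Theorem 17.4]{IK}. The weight is removed by Cauchy--Schwarz and a trivial bound.
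\end{proof}

\begin{lemma}[Poisson summation]\label{lem:poisson}
Let $v,W\le x^{O(1)}$ be positive integers with $W\asymp W_0$, let $1\le M\le x^{O(1)}$, and let $\xi\in\Z$. Up to a negligible error,
\[
 \sum_{m\equiv\xi\pmod{vW}}\psi_0\Big(\frac mM\Big)=\frac{I_0M}{vW}+\sum_{H\le PvW_0/M}\int\psi_0\Big(\frac{uvW}M\Big)\sum_h\Phi\Big(\frac hH\Big)e\Big(\frac{h\xi}{vW}-hu\Big)\,du,
\]
where $H$ runs over $2,4,8,\dots$. The integrand is supported on $u\asymp M/(vW_0)$.
\end{lemma}

\begin{proof}
In Poisson's formula, the coefficient of $e(h\xi/(vW))$ is $\int\psi_0(uvW/M)e(-hu)\,du$. It decays rapidly once $|h|$ exceeds $vW/M$. Now insert the partition of unity $\Phi$. (This way of separating $h$ from $W$ is taken from \cite{P1}.)
\end{proof}

We also use the standard consequence of Weil's bound
\begin{equation}\label{eq:weil}
 \sum_{b\le B,\ (b,n)=1}e\Big(\frac{k\bar b}n\Big)\ll n^{o(1)}(k,n)\Big(n^{1/2}+\frac Bn\Big).
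\end{equation}

\subsection{Automorphic forms and large sieve inequalities}
For a level $q\ge1$, the symbol $\sum_f$ denotes a sum over an orthonormal basis of exceptional Maass cusp forms for $\Gamma_0(q)$. We write their eigenvalues as $(1-\theta_f^2)/4$, so that $0<\theta_f\le\frac12$ by Selberg's theorem \cite{Se}. Their Fourier coefficients $\rho_f(n)$ at $\infty$ are normalized as in \cite{DI}. For $\ba=(a_n)_{n\sim\mN}$ and $Y\ge1$, we put
\begin{equation}\label{eq:norm}
 \|\ba\|_{q,Y}^2:=\|\ba\|_2^2+\sup_{\xi\in\R}\ \sum_f\left(\max\Big(1,\frac q\mN\Big)\frac{Y}{1+\xi^2}\right)^{\theta_f}\Big|\sum_{n\sim\mN}e\Big(\frac{n\xi}\mN\Big)a_n\rho_f(n)\Big|^2 .
\end{equation}

\begin{lemma}[Deshouillers--Iwaniec]\label{lem:di}
Let $\mN\ge\frac12$, $X\ge1$ and $q,\mN,X\le x^{O(1)}$. For any $\ba=(a_n)_{n\sim\mN}$, one has
\begin{equation}\label{eq:di1}
 \|\ba\|_{q,1}^2\ll x^{o(1)}\Big(1+\frac\mN q\Big)\|\ba\|_2^2
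\end{equation}
and
\begin{equation}\label{eq:di2}
\begin{aligned}
 \sum_fX^{\theta_f}\Big|\sum_na_n\rho_f(n)\Big|^2\ll{}&\Bigg|\sum_{q\mid c}\frac1c\sum_{m,n}\bar{a_m}a_nS(m,n;c)\,w\Big(\frac{X\sqrt{mn}}c\Big)\Bigg|\\
 &+x^{o(1)}\Big(1+\frac\mN q\Big)\|\ba\|_2^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \cite[Theorems 2 and 5]{DI}. The second is the consequence of the Kuznetsov formula with which the proof of \cite[Theorem 5]{DI} begins; see \cite[Section 8]{DI} and \cite[Section 3]{P1}.
\end{proof}

The weights on the variable $h$ will have the form
\begin{equation}\label{eq:phi}
 \phi(h)=\Phi\Big(\frac hH\Big)e\Big(h\Big(\frac jv-u\Big)\Big),\qquad j,v\in\Z,\quad 1\le v\le P^2,\quad |u|\le\frac{P^2}H .
\end{equation}
By Poisson summation, $\phi^*(\alpha):=\sum_h\phi(h)e(h\alpha)$ is negligible unless $\|\alpha+j/v-u\|\le P/H$. In particular,
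\begin{equation}\label{eq:phistar}
 \phi^*(\alpha)\text{ is negligible unless }\|v\alpha\|\le E/H .
\end{equation}

\begin{proposition}[Large sieve on average over the level]\label{prop:ls}
Let $\frac14\le L\le x$, $1\le H\le EL$ and $G,\mN\ge\frac12$. Let $t\in\Z$ with $0<|t|\le E$, and let $\phi$ be as in \eqref{eq:phi}. For $\ell,\ell'\in(L,4L]$, write $g=(\ell,\ell')$, $\ell=gk$ and $\ell'=gk'$, and define $\ba^{\ell,\ell'}=(a_n)$ by
\[
 a_n:=w\Big(\frac n\mN\Big)\sum_{t(hk'-h'k)=n}\phi(h)\bar{\phi(h')}.
\]
Put $Y:=H^2$ if $\mN>L/G$, and $Y:=1$ otherwise. Then
\[
 \sum_{\substack{\ell,\ell'\in(L,4L]\\(\ell,\ell')\sim G}}\big\|\ba^{\ell,\ell'}\big\|_{[\ell,\ell'],Y}^2\lp GL^2H\sqrt Y .
\]
\end{proposition}

\begin{proof}
We may assume that $G\le4L$. Put $K:=L/G$ and $\mQ:=16L^2/G$. Then $k,k'\asymp K$, and the level $q=gkk'$ satisfies $\mQ\ll q\le\mQ$. There are $O(L^2/G)$ pairs $\ell,\ell'$. The sequences vanish unless
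\begin{equation}\label{eq:Nsize}
 \mN\ll EHK\lp\mQ,
\end{equation}
which we assume. Given $h$, there are $O(1+\mN/K)$ relevant values of $h'$. Given $n$, the class of $h$ modulo $k$ is determined. Hence
\begin{equation}\label{eq:l1}
 \|\ba\|_1\ll H\Big(1+\frac\mN K\Big),\qquad\|\ba\|_\infty\ll1+\frac HK\lp G,\qquad\sum_{\ell,\ell'}\|\ba\|_2^2\lp L^2H\Big(1+\frac\mN K\Big).
\end{equation}
If $\mN\le K$, the result follows from \eqref{eq:di1}. From now on let $\mN>K$, so that $Y=H^2$ and $\sum\|\ba\|_2^2\lp L^2H^2$.

\emph{Reduction to a counting problem.} In \eqref{eq:norm}, the values of $\xi$ with $1+\xi^2>H^2$ are covered by \eqref{eq:di1}. It remains to bound the supremum over $\Xi\le\sqrt{1+\xi^2}<2\Xi$, for each of $O(\mL)$ values $1\le\Xi\le H$. We apply \eqref{eq:di2} to the twisted sequence, with
\[
 X:=\max\Big(1,\frac\mQ\mN\Big)\frac{H^2}{\Xi^2}\ge1 .
\]
The moduli that occur satisfy $c\asymp C:=\mN X$, and \eqref{eq:Nsize} gives
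\begin{equation}\label{eq:Csize}
 \Xi^2C\lp\mQ H^2 .
\end{equation}
Separate $m$ and $n$ by Mellin inversion in $w$, truncate the Mellin variable to $|\tau|\le E$, and open the Kloosterman sum. The sum over $m,n$ is then at most
\[
 \sum_{yy'\equiv1\pmod c}\big|F_{-\tau}(-y/c)F_\tau(y'/c)\big|,\qquad F_\tau(\alpha):=\sum_na_n\,e\Big(\frac{n\xi}\mN\Big)\Big(\frac n\mN\Big)^{i\tau/2}e(n\alpha).
\]
We have $|F_\tau|\le\|\ba\|_1\ll H\mN/K$. Let $V(n):=w(n/\mN)e(n\xi/\mN)(n/\mN)^{i\tau/2}$. By Fourier inversion,
\[
 F_\tau(\alpha)=\int_\R\hat V(\beta)\,\phi^*\big(tk'(\alpha+\beta)\big)\bar{\phi^*\big(tk(\alpha+\beta)\big)}\,d\beta,
\]
and the range $|\beta|>E^2\Xi/\mN$ contributes negligibly. Put $t_1:=vt$, so that $0<|t_1|\le E^2$. By \eqref{eq:phistar}, $F_{\pm\tau}(\pm\alpha)$ is negligible unless
\begin{equation}\label{eq:res}
 \|t_1k(\alpha+\beta)\|,\ \|t_1k'(\alpha+\beta)\|\le\frac EH\qquad\text{for some }|\beta|\le\frac{E^2\Xi}\mN .
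\end{equation}
This condition does not involve $\xi$ or $\tau$. Let $\mathcal Z$ be the number of tuples $(\ell,\ell',c,y,y')$ such that $q\mid c$, $c\asymp C$, the classes $y,y'$ modulo $c$ are mutually inverse, and both $y/c$ and $y'/c$ satisfy \eqref{eq:res}. It suffices to prove that
\begin{equation}\label{eq:Zgoal}
 \frac{H^2\mN^2}{K^2C}\,\mathcal Z\lp GL^2H^2 .
\end{equation}

\emph{Small representatives.} Write $c=kk'd$, so that $g\mid d$ and $d\asymp D:=C/K^2$. By \eqref{eq:res} with $\alpha=y/c$, there are integers
\[
 y_1\equiv t_1y\pmod{kd},\qquad y_2\equiv t_1y\pmod{k'd},\qquad\text{with}\quad|y_i+t_1c\beta|\ll\frac{EKd}H .
\]
The same $\beta$ occurs for $i=1,2$, and $y_1\equiv y_2\pmod d$. Using \eqref{eq:Nsize}, we obtain
\[
 y_2=y_1+\sigma d,\qquad|\sigma|\ll\Sigma:=1+\frac{EK}H,\qquad|y_1|,|y_2|\ll U:=\frac{E^4\Xi C}\mN .
\]
As $(k,k')=1$, the pair $(y_1,y_2)$ determines $t_1y$ modulo $c$. It therefore determines $y$, and hence $y'$, up to $E^2$ choices. Attach $y_1',y_2',\sigma'$ to $y'$ in the same way. Then
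\begin{equation}\label{eq:div}
 kd\mid y_1y_1'-t_1^2,\qquad k'd\mid y_2y_2'-t_1^2 .
\end{equation}
We count the tuples $(d,g,k,k',y_1,y_1',y_2,y_2')$, noting that each $d$ leaves $\lp1$ choices for $g$.

\emph{Case 1: both differences in \eqref{eq:div} are nonzero.} Fix $d$. Then $y_1y_1'-t_1^2$ is a nonzero multiple of $d$ of size $O(U^2)$, so the divisor bound gives $\lp U^2/D$ pairs with $y_1y_1'\ne0$. There are $O(U)$ pairs with $y_1y_1'=0$. They occur only if $d\le t_1^2$, so they obey the same bound. There are $O(\Sigma^2)$ choices for $\sigma,\sigma'$, and then $\lp1$ choices for $k,k'$ by \eqref{eq:div}. Summing over $d$, we get $\lp U^2\Sigma^2$ tuples.

\emph{Case 2: exactly one difference vanishes,} say the first. There are $O(KD)$ choices for $k,d$, then $\lp1$ for $y_1,y_1'$, then $O(\Sigma^2)$ for $\sigma,\sigma'$, and finally $\lp1$ for $k'$.

\emph{Case 3: both differences vanish.} There are $O(K^2D)$ choices for $k,k',d$, and $\lp1$ for the rest.

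Thus $\mathcal Z\lp U^2\Sigma^2+KD\Sigma^2+K^2D$. Since $H\Sigma/K\lp G$, the left-hand side of \eqref{eq:Zgoal} is
\[
 \lp G^2\Xi^2C+\frac{G^2\mN^2}K+\frac{H^2\mN^2}{K^2}\lp GL^2H^2+GLH^2+H^4,
\]
by \eqref{eq:Nsize} and \eqref{eq:Csize}. As $H\le EL$, this proves \eqref{eq:Zgoal}.
\end{proof}

\subsection{Kloostermania}
The following is Pascadi's refinement of \cite[Theorem 12]{DI}.

\begin{proposition}[Incomplete Kloosterman sums \cite{P1}]\label{prop:kl}
For every $\delta>0$ there is an integer $J=J(\delta)\ge1$ with the following property. Let $\frac12\le R,S,\mN\le x^{10}$, $1\le B\le x$ and $Y\ge1$. Let $\Psi$ be smooth and supported in $[\frac12,8]^2$, and let $\ba^{r,s}=(a^{r,s}_n)_{n\sim\mN}$ be complex sequences. Then, for either sign,
\[
\begin{aligned}
 &\sum_{\substack{r\sim R,\ s\sim S\\(r,s)=1}}\Bigg|\sum_na_n^{r,s}\sum_{\substack{b,c\\(rb,sc)=1}}\Psi\Big(\frac bB,\frac cB\Big)e\Big(\pm n\frac{\bar{rb}}{sc}\Big)\Bigg|\\
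 &\qquad\ll_\delta x^\delta\|\Psi\|_{C^J}\Big(\sum_{r,s}\|\ba^{r,s}\|_{rs,Y}^2\Big)^{1/2}B\sqrt{RS(RS+\mN)}\,\Big(1+\frac{B^2}{R^2SY}\Big)^{1/4}.
\end{aligned}
\]
\end{proposition}

\begin{proof}
For fixed $\Psi$, this is \cite[Corollary 5.14]{P1}, which is restated in \cite[Section 3.3]{P2}. The bound there is $x^\delta(\sum A_{r,s}^2)^{1/2}\mathcal I$, where
\[
 \mathcal I^2=D^2\mN R+\Big(1+\frac{C^2}{R^2SY}\Big)^{\theta_{\max}}CS(C+DR)(RS+\mN).
\]
We take $C=D=B$ and use $\theta_{\max}\le\frac12$. The hypothesis there is that $A_{r,s}^2$ dominates the two terms of \eqref{eq:norm}, with $q=rs$, at every cusp $1/s'$ with $s'\mid q$ and $(s',q/s')=1$. The scaling matrices used for these cusps are Atkin--Lehner involutions, so this reduces to the cusp $\infty$. Hence we may take $A_{r,s}=\|\ba^{r,s}\|_{rs,Y}$.

To obtain the dependence on $\Psi$, replace the absolute values by phases, and divide by the right-hand side without the factor $\|\Psi\|_{C^J}$. As all the data other than $\delta$ and $\Psi$ vary, this gives a pointwise bounded family of continuous linear functionals on the Fr\'echet space of smooth functions supported in $[\frac12,8]^2$. By the Banach--Steinhaus theorem, the family is dominated by a single $C^J$ norm.
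\end{proof}

\section{Convolutions with factorable weights}\label{sec:conv}

We first bound the sum \eqref{eq:sketch}. We then run the dispersion method for variables without small prime factors, and finally remove that restriction.

\begin{lemma}[Exponential sum bound]\label{lem:expo}
Let $L,H,t,\phi$ be as in Proposition~\ref{prop:ls}, and let $\delta,J,B$ be as in Proposition~\ref{prop:kl}. Let $1/B\le\kappa\le1$, let $(\omega_{b,c})$ be supported on $b,c\in(B,4B]$ with $|b-c|\le3\kappa B$, and let $|\nu_{\ell_1,\ell_2}|\le1$. Then the sum
\[
 \mK:=\sum_{b,c}\omega_{b,c}\sum_{\substack{\ell_1,\ell_2\sim\sqrt L\\(b\ell_1,c\ell_2)=1}}\nu_{\ell_1,\ell_2}\sum_h\phi(h)\,e\Big(th\frac{\bar{b\ell_1}}{c\ell_2}\Big)
\]
satisfies
\[
 |\mK|^2\lp\|\omega\|_2^2\left(\kappa B^2HL+x^\delta\kappa^{-J}\big(BHL^3+B^{3/2}H^{1/2}L^{9/4}\big)\right).
\]
\end{lemma}

\begin{proof}
Colour the primes red or blue, independently and uniformly at random. If $(\ell_1,\ell_2)=1$, then with probability at least $1/\tau(\ell_1\ell_2)$ all prime factors of $\ell_1$ are red and all those of $\ell_2$ are blue. Dividing $\nu_{\ell_1,\ell_2}$ by this probability, we express $\mK$ as an average over colourings. So we may assume that $\nu\lp1$ is supported on such pairs, for one fixed colouring.

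Choose a smooth $\Psi\ge0$, supported in $[\frac12,8]^2$, such that $\Psi(b/B,c/B)\ge1$ on the support of $\omega$ and
\[
 \|\Psi\|_{C^J}\ll\kappa^{-J},\qquad\sum_{b,c}\Psi(b/B,c/B)\ll\kappa B^2.
\]
Apply Cauchy--Schwarz in $b,c$ with this weight, and expand the square. Put
\[
 \ell=\ell_1\ell_2,\qquad\ell'=\ell_1'\ell_2',\qquad r=[\ell_1,\ell_1'],\qquad s=[\ell_2,\ell_2'],
\]
and define $g,k,k'$ as in Proposition~\ref{prop:ls}. Because of the colouring, $\ell$ determines $\ell_1,\ell_2$, and we have $(r,s)=1$ and $rs=[\ell,\ell']$. The two coprimality conditions together say that $(rb,sc)=1$, and
\[
 th\frac{\bar{b\ell_1}}{c\ell_2}-th'\frac{\bar{b\ell_1'}}{c\ell_2'}\equiv t(hk'-h'k)\frac{\bar{rb}}{sc}\pmod1 .
\]
The equation $h\ell'=h'\ell$ has $\lp HL$ solutions, which contribute $\lp\kappa B^2HL$.

In the remaining terms, split $n=t(hk'-h'k)$ according to its sign, and localize $|n|\sim\mN$ using $w$. Also put $g\sim G$, $r\sim R$ and $s\sim S$ in dyadic ranges. Then
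\[
 RS\asymp L^2/G,\qquad R\gg L/G,\qquad\mN\lp L^2/G.
\]
Each pair $(r,s)$ arises from $\lp1$ pairs $(\ell,\ell')$, and we keep the one with the largest contribution. By Propositions~\ref{prop:kl} and~\ref{prop:ls}, the latter applied with $\pm t$, each piece is
\[
\begin{aligned}
 &\lp x^\delta\kappa^{-J}\big(GL^2H\sqrt Y\big)^{1/2}\,\frac{BL^2}G\Big(1+\frac{B^2G^2}{L^3Y}\Big)^{1/4}\\
 &\ll x^\delta\kappa^{-J}BL^3H^{1/2}\big(Y^{1/4}+B^{1/2}L^{-3/4}\big).
\end{aligned}
\]
Since $Y\le H^2$, the lemma follows.
\end{proof}

Write $\log_k$ for the $k$-fold iterated logarithm, and set
\[
 z:=\exp\left(\frac{\log x\,\sqrt{\log_3x}}{\log_2x}\right).
\]
Then $z=x^{o(1)}$, while $\mL$ and $\tau(n)$ for $n\le x^{O(1)}$ are at most $z^{o(1)}$. We call an integer \emph{rough} if it has no prime factor $p\le z$. In particular, rough integers are coprime to $a$.

\begin{lemma}[Dispersion with rough variables]\label{lem:disp}
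Let $a\in\Z\setminus\{0\}$ and $\eps>0$, and let $\eta$ be small enough in terms of $\eps$. Suppose that $MN\asymp x$, $N\le M$, $Q_1,Q_2,Q_3\ge\frac12$,
\begin{equation}\label{eq:ranges}
 Q_1\le Px^{-\eps}N,\qquad NQ_2^4Q_3\le x^{1-\eps},\qquad Q_1Q_2Q_3\ge x^{1/2}P^{-3},
\end{equation}
and that either $NQ_3\le x^{1/2-\eps}$ or $Q_3<1$. Let $v\le P^2$ have $P^+(v)\le z$, and let $m_0,n_0\in\Z$ with $(n_0,v)=1$. Let $\alpha_m$, $\beta_n$, $c_{q_1,q_3}$ and $\gamma_{q_2}$ be $1$-bounded, and supported on
\[
 m\sim M,\quad n\sim N,\quad q_i\sim Q_i,\quad m\equiv m_0,\ n\equiv n_0\pmod v,\quad nq_1q_2q_3\text{ rough}.
\]
Then, with $q:=q_1q_2q_3$,
\[
 \mS:=\sum_{q_1,q_2,q_3}c_{q_1,q_3}\gamma_{q_2}\sum_{m,n}\alpha_m\beta_n\Big(\one_{mn\equiv a\pmod q}-\frac{\one_{(n,q)=1}}q\Big)\ll z^{-1/2+o(1)}\frac x{v^2}.
\]
\end{lemma}

\begin{proof}
Put $B:=NQ_3$ and $T:=N/Q_1$. The hypotheses give
\begin{equation}\label{eq:sizes}
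 B,N\ll x^{1/2}\ll M,\qquad BQ_2^2\ll x^{3/4},\qquad\frac{x^\eps}P\le T=\frac{BQ_2}{Q_1Q_2Q_3}\lp Q_2 .
\end{equation}
The variable $q_1\sim Q_1$ is always rough below.

\emph{Step 1: Cauchy--Schwarz.} Cut the progression $\{n\sim N:n\equiv n_0\pmod v\}$ into $O(N/(vN_1))$ segments $\mP$, each of at most $N_1:=\lfloor zQ_1\rfloor$ consecutive terms. Define
\[
 \mu_d=\mu_d(q_1):=\sum_{q_2q_3=d}c_{q_1,q_3}\gamma_{q_2}\ll z^{o(1)},
\]
\[
 \mX:=\sum_{n\in\mP}\sum_d\beta_n\mu_d\one_{mn\equiv a\pmod{q_1d}},\qquad\mY:=\sum_{n\in\mP}\sum_d\beta_n\mu_d\frac{\one_{(n,q_1d)=1}}{q_1d}.
\]
Note that $\mY\ll z^{1+o(1)}$ does not depend on $m$. There are $O(x/(v^2z))$ triples $(\mP,q_1,m)$, so
\[
 |\mS|^2\ll\frac x{v^2z}\,\mD,\qquad\mD:=\sum_{\mP}\sum_{q_1}\sum_{m\equiv m_0\pmod v}\psi_0\Big(\frac mM\Big)|\mX-\mY|^2 .
\]
We have to show that $\mD\ll z^{o(1)}x/v^2$. The terms of $|\mX|^2$ with $n=n'$ obey this bound, since $q_1d$ and $q_1d'$ divide $mn-a\ne0$.

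\emph{Step 2: solving the congruences.} Let $n\ne n'$ lie in $\mP$. The system
\[
 mn\equiv a\pmod{q_1d},\qquad mn'\equiv a\pmod{q_1d'}
\]
is soluble exactly when $(n,q_1d)=(n',q_1d')=1$ and $q_1(d,d')\mid n'-n$. In that case $n'=n+vq_1t$ with $0<|t|<z$. Roughness then forces $(d,d')=1$ and $(n,n')=1$. So the system is soluble if and only if
\begin{equation}\label{eq:solv}
 n'=n+vq_1t\ \text{ for some }0<|t|<z,\qquad(n,q_1)=1,\qquad(n'd,nd')=1,
\end{equation}
and it then defines one class modulo $W:=q_1dd'$.

Choose a solution $\xi$ which also satisfies $\xi n\equiv a\pmod v$. Write $\xi n-a=vq_1dr$ and $\xi n'-a=vq_1d'r'$. Eliminating $\xi$ gives $nd'r'-n'dr=at$, and we also have $\xi/(vW)=a/(nvW)+r/(nd')$. The solutions with $m\equiv m_0\pmod v$ form the class of $\xi+jW$ modulo $vW$, where $j\equiv(m_0-a\bar{n_0})\bar W\pmod v$. Therefore
\begin{equation}\label{eq:phase2}
 \frac{\xi+jW}{vW}\equiv\frac jv+\frac a{nvW}-at\frac{\bar{n'd}}{nd'}\pmod1 .
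\end{equation}
For the single congruence in $\mX\bar\mY$, the same computation with $W:=q_1d$ gives
\begin{equation}\label{eq:phase1}
 \frac{\xi+jW}{vW}\equiv\frac jv+\frac a{nvW}-a\frac{\bar{vq_1d}}n\pmod1 .
\end{equation}
By Lemma~\ref{lem:poisson},
\[
 \mD=\frac{I_0M}v\sum_\mP\mD_\mP-2\operatorname{Re}\mE_1+\mE_2+O\Big(z^{o(1)}\frac x{v^2}\Big).
\]
Here $\mE_1$ and $\mE_2$ collect the nonzero frequencies from $\mX\bar\mY$ and from the terms $n\ne n'$ of $|\mX|^2$ respectively, and
\[
 \mD_\mP:=\sum_{q_1,d,d'}\frac{\mu_d\bar{\mu_{d'}}}{dd'}\sum_{\substack{n,n'\in\mP\\(n,q_1d)=(n',q_1d')=1}}\beta_n\bar{\beta_{n'}}\left(\frac{\one_{n\ne n'}\one_{q_1\mid n-n'}\one_{(d,d')=1}}{q_1}-\frac1{q_1^2}\right).
\]
In $\mE_1$ and $\mE_2$ we have $e(ah/(nvW))=1+O(P/x)$, and the variables other than $h$ run over $\lp B^2Q_2^2$ tuples. By \eqref{eq:sizes}, we may drop this factor at a cost $\lp x^{1/4}$, and we do so.

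\emph{Step 3: the main term.} Removing the condition $n\ne n'$ changes $\mD_\mP$ by $O(z^{o(1)}N_1)$. So does removing the coprimality conditions. Indeed, for fixed $n$ and $q_1$, each of the two terms in the bracket has sum $O(z/Q_1)$ over $n'\in\mP$, and likewise with $n,n'$ exchanged. Moreover, for any rough $k\le x$, the integers up to $x$ which are not coprime to $k$ have reciprocal sum $O(z^{-1+o(1)})$. Hence
\[
 \mD_\mP\ll z^{o(1)}N_1+z^{o(1)}\sum_{q_1}\frac1{q_1^2}\sum_{0<i<q_1}\Big|\sum_{n\in\mP}\beta_ne\Big(\frac{in}{q_1}\Big)\Big|^2 .
\]
The reduced denominator $k$ of $i/q_1$ exceeds $z$ and is coprime to $v$, and each reduced fraction occurs $O(Q_1/k)$ times. By the additive large sieve, the fractions with $k\sim K$ contribute $O((K^2+N_1)N_1/(KQ_1))$ to the last sum. This is $O(N_1)$ for $z\ll K\ll Q_1$. Thus $\mD_\mP\ll z^{o(1)}N_1$, and the main term of $\mD$ is $O(z^{o(1)}x/v^2)$.

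\emph{Step 4: the sum $\mE_1$.} In the formula of Lemma~\ref{lem:poisson}, fix $H$ and $u$, and separate the factors of $W$ in $\psi_0(uvW/M)$ by Mellin inversion. Fix also the classes of $q_2$ and of $b:=q_1q_3$ modulo $v$, which determines $j$. Put $B_1:=Q_1Q_3=B/T$. Then $H\lp B_1Q_2/M$, and \eqref{eq:phase1} gives
\[
 \mE_1\lp\frac M{B_1Q_2}\sum_{\substack{n\sim N\\(n,av)=1}}\sum_{\substack{b\le4B_1\\(b,n)=1}}\Bigg|\sum_{\substack{q_2\sim Q_2\\(q_2,n)=1}}\sum_{0<|h|\le H}\nu_{h,q_2}\,e\Big(-ah\frac{\bar{vbq_2}}n\Big)\Bigg|
\]
for some $1$-bounded $\nu$. Apply Cauchy--Schwarz in $n,b$. There are $\lp HQ_2$ solutions to $hq_2'=h'q_2$. For the other terms we use \eqref{eq:weil} and the bound $\sum_{n\sim N}(hq_2'-h'q_2,n)\lp N$. We obtain
\[
 \frac{|\mE_1|^2}{x^2}\lp\frac H{Q_2}+\frac{H^2N^{1/2}}{B_1}+\frac{H^2}N\lp\frac{B_1}M+\frac{B_1Q_2^2N^{1/2}}{M^2}+\frac{B_1^2Q_2^2}{M^2N}\lp x^{-\eps},
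\]
by \eqref{eq:sizes}.

\emph{Step 5: the sum $\mE_2$.} Write $d=q_2q_3$ and $d'=q_2'q_3'$. Fix $t$, $H$ and $u$, together with the classes of $q_2q_2'$ and $q_1q_3q_3'$ modulo $v$, and use Mellin inversion as before. By \eqref{eq:solv} and \eqref{eq:phase2}, what remains is a sum $\mK$ as in Lemma~\ref{lem:expo}, with $-at$ in place of $t$ and
\[
 b=n'q_3,\qquad c=nq_3',\qquad\ell_1=q_2,\qquad\ell_2=q_2',\qquad L=Q_2^2 .
\]
All coefficients and conditions involving only $n,n',q_1,q_3,q_3'$ go into $\omega_{b,c}$. There are $O(NQ_1Q_3^2)$ such tuples, and each $(b,c)$ comes from $\lp1$ of them. Thus
\[
 \|\omega\|_2^2\lp\frac{B^2}T,\qquad H\le\frac{P^3Q_1LQ_3^2}M\asymp\frac{P^3LB^2}{xT},\qquad\mE_2\lp\frac{xT}{LB^2}\sup|\mK| .
\]
In particular $H\le EL$. Also $uH\ll P$, so $\phi$ has the form \eqref{eq:phi}.

Take $\delta:=\eps/8$ and $J:=J(\delta)$. If $B\le x^{1/2-\eps}$, we take $\kappa:=1$. Otherwise $q_3=q_3'=1$, so that $|b-c|\le vN_1\lp x^{-\eps}B$, and we take $\kappa:=x^{-\eps/(8J)}$. In both cases, Lemma~\ref{lem:expo} yields
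\[
\begin{aligned}
 \frac{|\mE_2|^2}{x^2}&\lp\frac{\kappa TH}L+x^{\eps/4}\left(\frac{THL}B+\frac{TH^{1/2}L^{1/4}}{B^{1/2}}\right)\\
 &\lp\frac{\kappa B^2}x+x^{\eps/4}\left(\frac{BQ_2^4}x+\Big(\frac{BTQ_2^3}x\Big)^{1/2}\right)\lp x^{-\eps/(8J)},
\end{aligned}
\]
where we used \eqref{eq:ranges} and $T\lp Q_2$. Since $J$ depends only on $\eps$, we have $\mE_1,\mE_2\ll x/P^4\le x/v^2$ once $\eta$ is small enough. This completes the proof.
\end{proof}

We can now prove our general estimate. Note that the coefficients of $q_1$ and $q_3$ need not separate.

\begin{proposition}[Convolution estimate]\label{prop:conv}
Let $a\in\Z\setminus\{0\}$ and $A,\eps>0$, and let $\alpha,\beta$ satisfy \eqref{eq:hyp}. Let $Q_1,Q_2,Q_3\ge1$ satisfy
\begin{equation}\label{eq:system}
 Q_1\le x^{-\eps}N,\qquad Q_3\le\max\Big(1,\frac{x^{1/2-\eps}}N\Big),\qquad NQ_2^4Q_3\le x^{1-\eps}.
\end{equation}
Then for any $c_{q_1,q_3}\ll\tau(q_1q_3)^{O(1)}$ and any divisor-bounded $(\gamma_{q_2})$,
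\[
 \sum_{\substack{q_1\le Q_1,\ q_2\le Q_2,\ q_3\le Q_3\\(q_1q_2q_3,a)=1}}c_{q_1,q_3}\gamma_{q_2}\,\Delta(\alpha*\beta;q_1q_2q_3,a)\ll_{\eps,A,a}\frac x{(\log x)^A}.
\]
\end{proposition}

\begin{proof}
Choose $\eta$ as in Lemma~\ref{lem:disp}, and write $q=q_1q_2q_3$. After a dyadic decomposition we may assume that $q_i\sim Q_i$, where $Q_i\ge\frac12$, the bounds \eqref{eq:system} hold, and either $NQ_3\le x^{1/2-\eps}$ or $Q_3<1$. By Lemma~\ref{lem:bv}, we may also assume that $Q_1Q_2Q_3\ge x^{1/2}P^{-2}$.

\emph{Small prime factors.} Write $k=k^\flat k^\sharp$, where $k^\sharp$ is rough and $P^+(k^\flat)\le z$. Let $\mathcal B$ be the set of $k\ll x$ with $k^\flat>P$, and put $\sigma:=\log_3x/\log z$. For $p\le z$, convexity gives $p^\sigma\le1+z^\sigma\log p/\log z$, so $\sum_{p\le z}p^{\sigma-1}\ll\log_2x$. By Rankin's trick,
\begin{equation}\label{eq:rankin}
 \sum_{k\in\mathcal B}\frac1k\ll\mL P^{-\sigma}\prod_{p\le z}(1-p^{\sigma-1})^{-1}\ll\mL^{O(1)-\eta\sqrt{\log_3x}}.
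\end{equation}
By Cauchy--Schwarz and the bound $\sum_{k\ll x}\tau(k)^{O(1)}\ll x\mL^{O(1)}$, the terms with $q\in\mathcal B$ contribute
\[
 \ll x\mL^{O(1)}\Big(\sum_{k\in\mathcal B}\frac1k\Big)^{1/2}.
\]
This is acceptable by \eqref{eq:rankin}, so we discard them.

\emph{The main term.} In the remaining terms we make the successive replacements
\[
 \frac{\one_{(mn,q)=1}}{\varphi(q)}\ \longrightarrow\ \frac{\one_{(mn,q^\flat)=1}}{\varphi(q^\flat)q^\sharp}\ \longrightarrow\ \frac{\one_{mn\equiv a\pmod{q^\flat}}}{q^\sharp}\ \longrightarrow\ \frac{\one_{mn\equiv a\pmod{q^\flat}}\one_{(n,q^\sharp)=1}}{q^\sharp}.
\]
The first and third cost $O(xz^{-1+o(1)})$. This is because $q^\sharp/\varphi(q^\sharp)=1+O(\mL/z)$, and because the values of $q^\sharp$ not coprime to a given $mn$ have reciprocal sum $O(z^{-1+o(1)})$. The second is acceptable by Lemma~\ref{lem:bv}, applied to the moduli $q^\flat\le P$. After this we discard the terms with $n\in\mathcal B$, again by Cauchy--Schwarz and \eqref{eq:rankin}.

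\emph{Conclusion.} Fix $q_1^\flat,q_2^\flat,q_3^\flat$ and $n^\flat$. We may assume that $(n^\flat,q^\flat)=1$, since $mn\equiv a\pmod{q^\flat}$. Put $v:=n^\flat q^\flat\le P^2$, and rename $mn^\flat$, $n^\sharp$, $q_i^\sharp$ as $m$, $n$, $q_i$. The new ranges satisfy the hypotheses of Lemma~\ref{lem:disp}. Once the class of $n$ modulo $v$ is fixed, the conditions $n^\flat\mid m$ and $mn\equiv a\pmod{q^\flat}$ place $m$ in a single class modulo $v$. All coefficients are $O(z^{o(1)})$. Applying Lemma~\ref{lem:disp} to each of the at most $v$ classes, we bound the total by
\[
 z^{-1/2+o(1)}\sum_{q_1^\flat,q_2^\flat,q_3^\flat,n^\flat\le P}\frac x{q_1^\flat q_2^\flat q_3^\flat n^\flat}\ll xz^{-1/3}\ll x\mL^{-A}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps$ is small. We apply Proposition~\ref{prop:conv} with $\eps':=\eps/10$ in place of $\eps$. For $(i)$, take
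\begin{equation}\label{eq:choice}
 Q_1:=x^{-\eps'}N,\qquad Q_2:=x^{1/8-\eps'},\qquad Q_3:=\max\Big(1,\frac{x^{1/2-\eps'}}N\Big).
\end{equation}
Since $NQ_3\ll x^{1/2}$, these satisfy \eqref{eq:system}. Also $Q_i\ge1$ and $Q_1Q_2Q_3\ge x^{5/8-3\eps'}\ge Q$. Hence $(\lambda_q)$ is a convolution of three $1$-bounded sequences supported in $[1,Q_i]$, and the claim follows. For $(ii)$, take the same $Q_1$, with $Q_2:=(x^{1-\eps'}/N)^{1/4}$ and $Q_3:=1$. Then $Q_1Q_2\ge Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
The sum is empty unless $\eps\le\frac18$, and then we use \eqref{eq:choice} again. Given $q$, let $q_1$ be its largest divisor not exceeding $Q_1$, and put $q_3:=q/q_1$. If $q_3>1$, then $q_1>Q_1x^{-\eps/2}$, so that $q_3\le x^{1/2-\eps/2+\eps'}/N\le Q_3$. Now replace the absolute values by coefficients $c_{q_1,q_3}$.
\end{proof}

\section{Primes and Hecke eigenvalues}\label{sec:primes}

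Let $g$ be either the constant function $1$ or $a_F$. Let $\mu_g$ be its Dirichlet inverse, and put $\Lambda_g:=\mu_g*(g\log)$. The sequences $g$, $\mu_g$ and $\Lambda_g/\mL$ are divisor-bounded up to $x$, by Deligne's bound in the second case. Vaughan's identity reads
\begin{equation}\label{eq:vaughan}
 \Lambda_g=\Lambda_g^{\le U}+\mu_g^{\le U}*(g\log)-\big(\mu_g^{\le U}*\Lambda_g^{\le U}\big)*g+\big(\mu_g^{>U}*g\big)*\Lambda_g^{>U},
\end{equation}
where the superscripts restrict the support. The first term will always be trivially acceptable.

To remove the condition $mn\le x$ from a bilinear term, we split $m$ and $n$ into intervals whose endpoints have ratio $1+\mL^{-A'}$, with $A'$ large. The boxes which straddle $mn=x$ or meet the region $mn\le x\mL^{-A'}$ contain $O(x\mL^{-A'})$ values of $mn$. By Cauchy--Schwarz they contribute $O(x\mL^{O(1)-A'/2})$. To each of the other $\mL^{O(A')}$ boxes we apply the results above, with $MN=x^{1+o(1)}$ in place of $x$. The choice \eqref{eq:choice} leaves enough room for this change.

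\begin{proof}[Proof of Corollary~\ref{cor:primes}]
By the prime number theorem, it suffices to treat $\Delta(\Lambda\one_{[1,x]};dq,a)$. Take $g=1$ and $U=x^{1/3}$ in \eqref{eq:vaughan}. On any interval in $[1,x]$, the functions $1$ and $\log$ have discrepancy $O(\mL)$. So the second term, and the part of the third term whose first factor is at most $U$, contribute $O(x^{1/3+5/8+o(1)})$.

The remaining terms give convolutions whose shorter length is $N\ge x^{1/3-o(1)}$. One factor is $1$ or $\Lambda$ restricted to an interval, so it satisfies the Siegel--Walfisz condition. The second claim now follows as in Theorem~\ref{thm:abs}. For the first, note that $Q_1\ge D$ in \eqref{eq:choice}. Write $(\lambda_q)$ as a convolution of sequences supported in $[1,Q_1/D]$, $[1,Q_2]$ and $[1,Q_3]$. Then merge $d$ with the first variable, and apply Proposition~\ref{prop:conv}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hecke}]
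Take $g=a_F$ and $U=x^{1/100}$. We use two known facts. First, for $(b,q)=1$ one has
\[
 \sum_{n\le X,\ n\equiv b\pmod q}a_F(n)\ll(qX)^{o(1)}\big(X^{1/3}+q^{1/2}\big).
\]
This is due to Smith \cite{Sm} for $q\le X^{2/3}$, and follows from Deligne's bound otherwise. Second, for any fixed $A'$ one has $\sum_{n\le X}\Lambda_g(n)\chi(n)\ll X(\log X)^{-A'}$, uniformly for Dirichlet characters $\chi$ of modulus at most $(\log X)^{A'}$; see \cite[Chapter 5]{IK} and \cite{HR}.

By the second fact, $\Lambda_g$ restricted to an interval satisfies the Siegel--Walfisz condition. It also shows that it suffices to bound the weighted sum of $\Delta(\Lambda_g\one_{[1,x]};q,a)$, since higher prime powers contribute $O(x^{5/8+o(1)})$. By the first fact and partial summation, the second and third terms of \eqref{eq:vaughan} contribute $O(U^2Qx^{1/3+o(1)})=O(x^{0.99})$. The last term gives convolutions with both lengths $\gg x^{1/100}$, and Theorem~\ref{thm:main}.$(i)$ applies to them.
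\end{proof}

\end{document}
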